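\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sht}{ht}

\title[Distribution of Artin--Mazur formal groups]
{The distribution of Artin--Mazur formal groups of Calabi--Yau hypersurfaces over a finite field}
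\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a finite field $\F_q$. We prove that, as the dimension grows, the Artin--Mazur formal groups of smooth Calabi--Yau hypersurfaces over $\F_q$ become equidistributed among all one-dimensional formal groups: each truncation occurs with probability inversely proportional to the order of its automorphism group. In particular, the hypersurfaces of quasi-$F$-split height $h$ have limiting density $(q-1)q^{-h}$, so every finite height occurs over every finite field in all large dimensions. Over $\F_p$, the $p$-adic field generated by Frobenius is distributed according to Serre's mass formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Calabi--Yau variety $X$ in characteristic $p$ carries a one-dimensional formal group, constructed by Artin and Mazur \cite{AM}. Its height $\sht(X)\in\Z_{>0}\cup\{\infty\}$ equals one exactly when $X$ is $F$-split, and Yobuko \cite[Theorem 4.5]{Yob} identified it in general with the quasi-$F$-split height. It is natural to ask which heights, and more finely which formal groups, occur over a given finite field, and how often.

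Examples have mostly been found one at a time. Quartic K3 surfaces of all possible heights were exhibited by computer over $\F_2$ by Kedlaya--Sutherland \cite{KS}, over $\F_3$ by Kawakami--Takamatsu--Yoshikawa \cite{KTY1}, and over $\F_5$ and $\F_7$ by Batubara--Garzella--Pan \cite{BGP}. The last two works rely on the Fedder type criterion of \cite{KTY1}. The same criterion yields Calabi--Yau hypersurfaces of every even height over $\F_2$ \cite{KTY1}, and of every height over $\overline{\F}_p$ \cite{KTY2}.

By that criterion, the condition $\sht(X)>h$ is given by $h$ equations in the coefficients of a hypersurface, so one expects it to hold with probability about $q^{-h}$ over $\F_q$. When $q$ is fixed, the Lang--Weil estimate says nothing about this, and does not even provide a single smooth solution. In this paper we show that the expectation is correct in large dimension, and that it extends to the whole formal group.

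\subsection{Equidistribution of Artin--Mazur formal groups}

Let $k=\F_q$ have characteristic $p$, and let $S_N$ be the space of forms of degree $N$ in $k[x_1,\ldots,x_N]$, where $N\geq4$. For $0\neq f\in S_N$, we write $X_f\subseteq\PP^{N-1}_k$ for the hypersurface defined by $f$ and $\Phi_f$ for its Artin--Mazur formal group in degree $N-2$. Let $S_N^{\mathrm{sm}}$ be the set of $f\neq0$ for which $X_f$ is smooth, and hence a Calabi--Yau variety.

Recall that an \emph{$n$-bud} over $k$ is an element of $k[x,y]/(x,y)^{n+1}$ satisfying the axioms of a commutative formal group law modulo terms of degree $n+1$. Isomorphisms of $n$-buds are given by invertible substitutions in $tk[t]/(t^{n+1})$. A one-dimensional formal group $\Phi$ over $k$ determines an $n$-bud $\Phi^{\leq n}$ up to isomorphism.

\begin{theo}\label{thmA}
Let $k=\F_q$ be any finite field, $n\geq1$, and $G$ an $n$-bud over $k$. Then
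\[
\lim_{N\to\infty}\frac{\#\{f\in S_N^{\mathrm{sm}}\mid \Phi_f^{\leq n}\cong G\}}{\#S_N^{\mathrm{sm}}}
=\frac{q-1}{\#\Aut_k(G)}.
\]
\end{theo}

\noindent
The right-hand side is the probability that a uniformly chosen $n$-bud is isomorphic to $G$. In particular, to any finite order, every one-dimensional formal group over $k$ is the Artin--Mazur formal group of a smooth Calabi--Yau hypersurface over $k$.

\begin{coro}\label{corB}
For every finite field $\F_q$ and every integer $h\geq1$, we have
\[
\lim_{N\to\infty}\frac{\#\{f\in S_N^{\mathrm{sm}}\mid \sht(X_f)=h\}}{\#S_N^{\mathrm{sm}}}=\frac{q-1}{q^h}.
\]
Hence smooth Calabi--Yau hypersurfaces of height $h$ exist over $\F_q$ in all sufficiently large dimensions, and the proportion of those that are not quasi-$F$-split tends to zero.
\end{coro}

If $k=\F_p$ and $\Phi_f$ has finite height $h$, then the Frobenius endomorphism $\pi_f$ of $\Phi_f$ generates a totally ramified extension of $\Q_p$ of degree $h$. All such extensions occur, with the weights of Serre's mass formula \cite{Ser}.

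\begin{coro}\label{corC}
Let $k=\F_p$, and let $L/\Q_p$ be a finite totally ramified extension with discriminant $(p^{d(L)})$. Then
\[
\lim_{N\to\infty}\frac{\#\{f\in S_N^{\mathrm{sm}}\mid \sht(X_f)<\infty,\ \Q_p(\pi_f)\cong L\}}{\#S_N^{\mathrm{sm}}}
=\Bigl(1-\frac1p\Bigr)\frac{p^{-d(L)}}{\#\Aut(L/\Q_p)}.
\]
\end{coro}

These statements are asymptotic in the dimension. They do not decide which heights occur in a given small dimension. In particular, we do not answer the question in \cite{KTY1} about quintic threefolds of height greater than $60$.

\subsection{Strategy of the proof of Theorem \ref{thmA}}\

\textbf{Step 1.}
In Section \ref{sec:prelim}, we attach a formal group law $\Gamma_v$ over $k$ to each sequence $v=(v_1,v_2,\ldots)$ in $k$, and a sequence $v(f)$ to each $f\in S_N$, in such a way that $\Phi_f\cong\Gamma_{v(f)}$. The three results above then follow from the next theorem, in which $f$ is uniformly distributed in $S_N$.

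\begin{theo}\label{thmD}
For all $h\geq0$ and $\xi\in k^h$, we have
\[
\lim_{N\to\infty}\Prob\bigl(f\in S_N^{\mathrm{sm}},\ (v_1(f),\ldots,v_h(f))=\xi\bigr)
=q^{-h}\prod_{j\geq1}(1-q^{-j}).
\]
\end{theo}

\textbf{Step 2.}
The parameter $v_i(f)$ is the reduction of a function $w_i\colon S_N\to W(k)$, up to a correction involving higher $p$-adic digits of $w_1,\ldots,w_{i-1}$. The function $w_i$ has degree $p^i-1$ in the coefficients of $f$. However, we show in Section \ref{sec:w} that its degree modulo $p$ with respect to finite differences is at most
\[
D_i:=(p-1)(2i-1),
\]
and that each further digit raises this bound by only $p-1$. Thus $D_i$ differences remove the correction and leave a multi-additive form $T_i$.

\textbf{Step 3.}
We construct sets of monomials on whose spans $T_i$ is a diagonal form with at least $cN^2$ terms, for some $c>0$. This bounds the relevant character sums by $e^{-c'N^2}$, for some $c'>0$. The exponent $N^2$ matters, since being singular at a given rational point has probability only $q^{-N}$.

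\textbf{Step 4.}
In Section \ref{sec:smooth}, we sieve out the singular hypersurfaces. The sieve of Poonen \cite{Poo} loses a B\'ezout factor $N^N$ when the dimension and the degree grow together. We overcome this loss with the linear analogue of Kneser's addition theorem. It shows that a point of large degree either can be treated like a point of small degree, or imposes many more than $N\log N$ conditions, or lies in a small linear subspace.

\subsection{Related work}
\begin{itemize}
\item The logarithm of $\Phi_f$ was computed by Stienstra \cite{Sti}, and our parameters come from Honda's theory \cite{Hon}. The sequence $(w_i)$ is, up to normalization, the one used by Vlasenko \cite{Vla} to study the integrality and the local invariants of formal groups.
\item Cais--Ellenberg--Zureick-Brown \cite{CEZB} proposed random Dieudonn\'e modules as a model for $p$-adic invariants of curves over a fixed finite field. Theorem \ref{thmA} is a statement of the same kind.
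\item The method of Steps 2 and 3 draws on the non-classical polynomials of Tao--Ziegler \cite{TZ} and the analytic rank of Gowers--Wolf \cite{GW} and Lovett \cite{Lov}. We prove the few facts about them that we need.
\item The device of adding random $p$-th powers to decouple partial derivatives is due to Poonen \cite{Poo}. See Bucur--Kedlaya \cite{BK} for a version with explicit error terms.
\end{itemize}

\subsection{Notation and terminologies}
\begin{itemize}
\item The field $k=\F_q$ is fixed throughout, and all limits are taken as $N\to\infty$.
\item We put $W:=W(k)$ and $K:=W[1/p]$. We write $\sigma$ for the Frobenius of $K$, $[a]$ for the Teichm\"uller lift of $a\in k$, $\bar w\in k$ for the reduction of $w\in W$, and $\ord$ for the valuation with $\ord(p)=1$.
\item For a tuple $\mu$ of non-negative integers, $|\mu|$ is the sum of its entries and $s(\mu)$ is the sum of all their base-$p$ digits. Legendre's formula gives
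\begin{equation}\label{eq:legendre}
\ord\binom{|\mu|}{\mu}=\frac{s(\mu)-s(|\mu|)}{p-1}.
\end{equation}
\item For a function $w$ on an abelian group, we put $\nabla_gw(f):=w(f+g)-w(f)$.
\item $\Prob$ and $\E$ refer to the uniform measure on a finite set, by default $S_N$.
\item A form is \emph{singular} at a point if it vanishes there together with all its first partial derivatives.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Parameters for formal groups}

Let $\cD:=W_\sigma[[F]]$ be the twisted power series ring with $Fa=\sigma(a)F$. The larger ring $K_\sigma[[F]]$ acts on $tK[[t]]$ by $(aF^j)*\ell:=a\,\ell^{\sigma^j}(t^{p^j})$. Given $u\in p+\cD F$, a series $\ell\in t+t^2K[[t]]$ is \emph{of type $u$} if $u*\ell\in pW[[t]]$.

\begin{thm}[{\cite[Sections 2 and 3]{Hon}}]\label{thm:honda}
A series of type $u$ is the logarithm of a formal group law over $W$, and two series of the same type define isomorphic laws over $W$. Conversely, the logarithm of any one-dimensional formal group law over $W$ is of type $u$ for some $u\in p+\cD F$.
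\end{thm}

\begin{defn}
For a sequence $v=(v_i)_{i\geq1}$ in $k$, we put
\[
u_v:=p-\sum_{i\geq1}[v_i]F^i,\qquad \ell_v:=(u_v^{-1}p)*t.
\]
We write $\Gamma_v$ for the reduction to $k$ of the formal group law with logarithm $\ell_v$.
\end{defn}

Equivalently, $\ell_v$ is determined by
\begin{equation}\label{eq:functional}
p\,\ell_v(t)-\sum_{i\geq1}[v_i]\,\ell_v^{\sigma^i}(t^{p^i})=pt.
\end{equation}

\begin{lem}\label{lem:buds}
\begin{enumerate}
\item The height of $\Gamma_v$ is $\inf\{i\mid v_i\neq0\}$.
\item Let $n\geq1$ and $h:=\lfloor\log_pn\rfloor$. Then $\Gamma_v^{\leq n}$ depends only on $(v_1,\ldots,v_h)$. For every $n$-bud $G$, the proportion of $(v_1,\ldots,v_h)\in k^h$ with $\Gamma_v^{\leq n}\cong G$ is $(q-1)/\#\Aut_k(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:functional}, if $v_j=v_j'$ for all $j<i$, then
\begin{equation}\label{eq:triangular}
\ell_v-\ell_{v'}\equiv p^{-1}([v_i]-[v_i'])\,t^{p^i}\pmod{t^{p^i+1}}.
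\end{equation}
Taking $v'=0$, we see that if $v_j=0$ for $j<i$, then multiplication by $p$ on $\Gamma_v$ is $v_it^{p^i}$ modulo $t^{p^i+1}$. This proves (1). The first assertion of (2) also follows from \eqref{eq:triangular}.

Consider the substitutions $\psi_c(t)=t+\sum c_mt^m$, where $c_m\in k$ and $m$ runs over the integers in $[2,n]$ that are not powers of $p$. We assign the index $m$ to $c_m$ and the index $p^i$ to $v_i$. The formula $\psi_c^{-1}\Gamma_v(\psi_c(x),\psi_c(y))$ defines a map from $k^{n-1}$ to the set of $n$-buds. If two sets of parameters first differ at the index $m$, then the corresponding buds differ in degree $m$ by
\[
(c_m-c'_m)\bigl(x^m+y^m-(x+y)^m\bigr)\quad\text{or}\quad (v_i-v_i')\,\frac{x^m+y^m-(x+y)^m}{p},
\]
according as $m$ is not a power of $p$ or $m=p^i$. In either case the difference is non-zero in $k[x,y]$, so the map is injective. There are exactly $q^{n-1}$ $n$-buds by Lazard's theorem \cite{Laz}, so the map is bijective. The required proportion is therefore the proportion of all $n$-buds that are isomorphic to $G$. Since the group of invertible substitutions has order $(q-1)q^{n-1}$, we conclude by the orbit-stabilizer formula.
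\end{proof}

\begin{lem}\label{lem:normal}
Let $u=p-\sum_{i\geq1}w_iF^i$ with $w_i\in W$. Then there is a unique pair $(\varepsilon,v)$ with $\varepsilon\in1+\cD F$ and $\varepsilon u=u_v$. For each $i$, the elements $v_1,\ldots,v_{i-1}$ and $v_i-\bar w_i$ depend only on
\[
y_i:=(w_j\bmod p^{i-j+1})_{j<i}\in A_i:=\prod_{1\leq j<i}W/p^{i-j+1}W.
\]
\end{lem}

\begin{proof}
Write $\varepsilon=1+\sum\varepsilon_jF^j$. The equation $\varepsilon u=u_v$ reads
\begin{equation}\label{eq:normal}
[v_j]+p\varepsilon_j=w_j+\sum_{0<l<j}\varepsilon_{j-l}\,\sigma^{j-l}(w_l)\qquad(j\geq1),
\end{equation}
which determines $v_j$ and $\varepsilon_j$ recursively. We show by induction on $j<i$ that $y_i$ determines $v_j$ and $\varepsilon_j\bmod p^{i-j}$. Indeed, $i-(j-l)\geq i-j+1$ for $l\geq1$, so $y_i$ determines the right-hand side of \eqref{eq:normal} modulo $p^{i-j+1}$. Finally, \eqref{eq:normal} for $j=i$, read modulo $p$, shows that $y_i$ determines $v_i-\bar w_i$.
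\end{proof}

\subsection{The formal group of a hypersurface}

We put
\[
M:=\Bigl\{m\in\Z^N\Bigm| m_j\geq-1\text{ for all }j,\ \sum_jm_j=0\Bigr\},\qquad e_m:=x_1^{m_1+1}\cdots x_N^{m_N+1}.
\]
For $f=\sum_{m\in M}a_me_m\in S_N$, let $\tilde f:=\sum[a_m]e_m$, and let $b_i(f)\in W$ be the coefficient of $(x_1\cdots x_N)^{p^i-1}$ in $\tilde f^{\,p^i-1}$. Let $\mathcal R_i$ be the set of $\mu\in\Z_{\geq0}^M$ with $|\mu|=p^i-1$ and $\sum_m\mu_m\,m=0$. Then
\begin{equation}\label{eq:b}
b_i(f)=\sum_{\mu\in\mathcal R_i}\binom{p^i-1}{\mu}[a]^\mu,\qquad\text{where }[a]^\mu:=\prod_m[a_m]^{\mu_m}.
\end{equation}
We set $B:=\sum_{i\geq0}p^{-i}b_i(f)F^i$ and define $w_i(f)\in K$ by $pB^{-1}=p-\sum_{i\geq1}w_i(f)F^i$. Since $b_0=1$, we have
\begin{equation}\label{eq:w}
w_i=p^{1-i}\sum_{r\geq1}(-1)^{r-1}\sum_{\substack{i_1+\cdots+i_r=i\\ i_1,\ldots,i_r\geq1}}
b_{i_1}\,\sigma^{i_1}(b_{i_2})\cdots\sigma^{i_1+\cdots+i_{r-1}}(b_{i_r}).
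\end{equation}

\begin{prop}\label{prop:parameters}
We have $w_i(f)\in W$ for all $i$ and $f$. Let $v(f)$ be the sequence attached to $pB^{-1}$ by Lemma \ref{lem:normal}. If $f\neq0$, then $\Phi_f\cong\Gamma_{v(f)}$.
\end{prop}

\begin{proof}
If $f=0$, then all $w_i(f)$ vanish. Suppose that $f\neq0$, so that $\tilde f$ defines a flat lift of $X_f$ over $W$. By \cite[Theorem 1]{Sti}, the Artin--Mazur formal group of this lift has a group law over $W$ with logarithm $\sum_{n\geq1}\beta_nt^n/n$, where $\beta_n$ is the coefficient of $(x_1\cdots x_N)^{n-1}$ in $\tilde f^{\,n-1}$. Its reduction to $k$ is $\Phi_f$. By Cartier's $p$-typification theorem \cite[Section 16.4]{Haz}, keeping only the terms with $n$ a power of $p$ gives an isomorphic law over $W$. Its logarithm is $B*t$.

By Theorem \ref{thm:honda}, the series $B*t$ is of some type $u'$. This means that $u'B=p\varepsilon'$ with $\varepsilon'\in1+\cD F$. Hence $pB^{-1}=\varepsilon'^{-1}u'\in\cD$, which is the first assertion. If $\varepsilon\,pB^{-1}=u_{v(f)}$, then $u_{v(f)}*(B*t)=p\,(\varepsilon*t)$. Thus $B*t$ and $\ell_{v(f)}$ are of the same type, and Theorem \ref{thm:honda} gives the second assertion.
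\end{proof}

\subsection{Two inequalities}

The first inequality combines Weyl differencing with the monotonicity of analytic rank under restriction (cf.~\cite{GW}, \cite{Lov}).

\begin{lem}\label{lem:weyl}
Let $V$ be a finite abelian group, $P\colon V\to\mathbb R/\Z$ a function, and $D\geq1$. Suppose that $\tau(g_1,\ldots,g_D):=\nabla_{g_1}\cdots\nabla_{g_D}P(f)$ does not depend on $f$. Then $\tau$ is additive in each variable, and for all subgroups $V_1,\ldots,V_D\subseteq V$ we have
\[
\bigl|\E_{f\in V}\,e^{2\pi\sqrt{-1}P(f)}\bigr|^{2^D}\leq\E_{g_1\in V_1,\ldots,g_D\in V_D}\,e^{2\pi\sqrt{-1}\,\tau(g_1,\ldots,g_D)}.
\]
\end{lem}

\begin{proof}
Additivity follows from $\nabla_{g+g'}=\nabla_g+\nabla_{g'}+\nabla_g\nabla_{g'}$. When all $V_j$ equal $V$, the inequality follows from $D$ applications of the Cauchy--Schwarz inequality. With the other variables fixed, the average over $g_j\in V_j$ is $1$ if $\tau$ vanishes on $V_j$ and $0$ otherwise. Hence the right-hand side does not decrease when we shrink the subgroups one at a time.
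\end{proof}

The second is the linear analogue of Kneser's theorem, which we need only for finite fields.

\begin{thm}[\cite{HLX}]\label{thm:kneser}
Let $L/k$ be a finite extension and $A,A'\subseteq L$ non-zero $k$-subspaces. Let $AA'$ be the span of all products, and let $H$ be the subfield $\{z\in L\mid zAA'\subseteq AA'\}$. Then
\[
\dim_kAA'\geq\dim_kA+\dim_kA'-\dim_kH.
\]
\end{thm}

\section{Structure of the functions $w_i$}\label{sec:w}

In this section, we bound the degree of $w_i$ with respect to finite differences, compute its leading part on suitable monomials, and deduce an estimate for character sums. Recall that $D_i=(p-1)(2i-1)$.

\subsection{Finite differences}

Since $\sigma([a_m])=[a_m]^p$, substituting \eqref{eq:b} into \eqref{eq:w} and expanding formally gives
\begin{equation}\label{eq:expansion}
w_i(f)=\sum_{\mu\in\mathcal R_i}c_{i,\mu}[a]^\mu\qquad(c_{i,\mu}\in\Q).
\end{equation}
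A term of \eqref{eq:w} contributes to $c_{i,\mu}$ through the decompositions
\begin{equation}\label{eq:decomposition}
\mu=\mu^{(1)}+p^{i_1}\mu^{(2)}+\cdots+p^{i_1+\cdots+i_{r-1}}\mu^{(r)},\qquad\mu^{(j)}\in\mathcal R_{i_j}.
\end{equation}

\begin{prop}\label{prop:degree}
For all $D\geq0$ and $f,g_1,\ldots,g_D\in S_N$, we have
\[
\ord\bigl(\nabla_{g_1}\cdots\nabla_{g_D}w_i(f)\bigr)\geq\frac{D-D_i}{p-1}.
\]
\end{prop}

\begin{proof}
First, we bound the coefficients. In \eqref{eq:decomposition} we have $s(\mu)\leq\sum_js(\mu^{(j)})$. By \eqref{eq:legendre}, the corresponding product of multinomial coefficients has valuation at least $s(\mu)/(p-1)-i$. Therefore
\begin{equation}\label{eq:coefficient}
\ord(c_{i,\mu})\geq1-2i+\frac{s(\mu)}{p-1}=\frac{s(\mu)-D_i}{p-1}.
\end{equation}

Next, we show that every $D$-fold difference of the Teichm\"uller map $k\to W$ has valuation at least $(D-1)/(p-1)$. For $z_0,\ldots,z_D\in k$ and $n\geq1$, the difference at $z_0$ in the directions $z_1,\ldots,z_D$ is congruent modulo $p^n$ to
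\[
\sum_{I\subseteq\{1,\ldots,D\}}(-1)^{D-\#I}\Bigl([z_0]+\sum_{j\in I}[z_j]\Bigr)^{q^n}
=\sum_{\substack{|\nu|=q^n\\ \nu_1,\ldots,\nu_D\geq1}}\binom{q^n}{\nu}[z_0]^{\nu_0}\cdots[z_D]^{\nu_D}.
\]
Here $s(\nu)\geq D$ and $s(q^n)=1$, so the claim follows from \eqref{eq:legendre} by letting $n\to\infty$.

Finally, the function $f\mapsto[a]^\mu$ is a product of $s(\mu)$ functions of the form $f\mapsto[a_m^{p^j}]$, and the maps $f\mapsto a_m^{p^j}$ are additive. By the rule
\[
\nabla_g(PQ)(f)=\nabla_gP(f)\,Q(f+g)+P(f)\,\nabla_gQ(f),
\]
a $D$-fold difference of $[a]^\mu$ is a sum of products of $s(\mu)$ differences of the Teichm\"uller map, whose orders add up to $D$. Its valuation is thus at least $(D-s(\mu))/(p-1)$. Together with \eqref{eq:expansion} and \eqref{eq:coefficient}, this proves the assertion.
\end{proof}

\begin{defn}
By Proposition \ref{prop:degree}, all $(D_i+1)$-fold differences of $\bar w_i\colon S_N\to k$ vanish. Hence
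\[
T_i(g_1,\ldots,g_{D_i}):=\nabla_{g_1}\cdots\nabla_{g_{D_i}}\bar w_i(f)\in k
\]
is independent of $f$ and additive in each variable.
\end{defn}

\subsection{A diagonal restriction of $T_i$}

\begin{conv}\label{conv:kappa}
In this subsection, we fix $i$ with $(p,i)\neq(2,1)$, so that $D:=D_i\geq2$. We choose a vector $\kappa=(\kappa_1,\ldots,\kappa_D)$ of powers of $p$ as follows. If $i=1$, all entries are $1$. If $i\geq2$, then
\begin{itemize}
\item the value $1$ occurs $2p-1$ times,
\item the value $p^j$ occurs $2p-2$ times for each $1\leq j\leq i-2$, and
\item the value $p^{i-1}$ occurs $p-2$ times.
\end{itemize}
In both cases $\kappa$ has $D$ entries, one of them is $1$, and $|\kappa|=p^i-1$.
\end{conv}

\begin{lem}\label{lem:design}
There is a constant $c>0$, depending only on $p$ and $i$, with the following property. For all large $N$, there exist a set $R$ with $\#R\geq cN^2$ and pairwise distinct elements $m_{a,\rho}\in M$ $(1\leq a\leq D,\ \rho\in R)$ such that, for $0\neq\mu\in\Q^D$ and $\rho_1,\ldots,\rho_D\in R$,
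\[
\sum_{a=1}^D\mu_a\,m_{a,\rho_a}=0\iff\rho_1=\cdots=\rho_D\ \text{ and }\ \mu\in\Q\kappa.
\]
\end{lem}

\begin{proof}
Let $\cC$ be the set of vectors in $\{-1,0,1\}^D$ that are orthogonal to $\kappa$. We claim that $\cC^\perp=\Q\kappa$. If $\mu\in\cC^\perp$, then $\mu_a=\mu_b$ whenever $\kappa_a=\kappa_b$. If $\kappa_b=p\kappa_a$, then at least $p$ entries of $\kappa$ equal $\kappa_a$. The vector with $1$ in position $b$ and $-1$ in $p$ of these positions lies in $\cC$, so $\mu_b=p\mu_a$. This proves the claim.

Put $L:=D\cdot\#\cC$, and let $\gamma(1),\ldots,\gamma(L)$ be a list consisting of $D$ consecutive blocks, each of which enumerates $\cC$. Put $n:=\lfloor N/(L(L+1))\rfloor$ and $R:=\{1,\ldots,n\}^2$. We label $L(L+1)n$ of the $N$ coordinates by the pairs $(t,z)$ with $1\leq t\leq L$ and $1\leq z\leq(L+1)n$. To $\rho=(\alpha,\beta)\in R$ we attach the line
\[
\{(t,\alpha+\beta t)\mid1\leq t\leq L\}.
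\]
Two distinct lines share at most one point. We define $m_{a,\rho}$ to have the entry $\gamma(t)_a$ at $(t,\alpha+\beta t)$, and zero elsewhere. Since $\cC=-\cC$, the entries sum to zero, and so $m_{a,\rho}\in M$.

The implication $\Leftarrow$ is clear. Conversely, suppose that $\sum\mu_am_{a,\rho_a}=0$. Choose $b$ with $\mu_b\neq0$ and put $\rho:=\rho_b$. The other lines among $\rho_1,\ldots,\rho_D$ meet the line $\rho$ in at most $D-1$ points, so one of its $D$ blocks avoids all of them. Reading the relation on that block, we find that the vector obtained from $\mu$ by setting to zero the entries with $\rho_a\neq\rho$ lies in $\cC^\perp=\Q\kappa$. This vector is non-zero, and no entry of $\kappa$ vanishes. Thus all $\rho_a$ equal $\rho$ and $\mu\in\Q\kappa$.

For a fixed $\rho$, the equivalence shows that the $m_{a,\rho}$ are distinct and non-zero, since $D\geq2$ and $\kappa$ has positive entries. Each of them has at least two non-zero entries, so it determines $\rho$.
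\end{proof}

\begin{prop}\label{prop:diagonal}
In the notation of Lemma \ref{lem:design}, there exists $\theta\in\F_p^\times$ such that
\[
T_i\Bigl(\sum_{\rho\in R}z_{1,\rho}e_{m_{1,\rho}},\ldots,\sum_{\rho\in R}z_{D,\rho}e_{m_{D,\rho}}\Bigr)
=\theta\sum_{\rho\in R}z_{1,\rho}^{\kappa_1}\cdots z_{D,\rho}^{\kappa_D}
\]
for all $z_{a,\rho}\in k$.
\end{prop}

\begin{proof}
Both sides are additive in each of the $D$ arguments, so it suffices to evaluate $T_i$ on $g_a=z_ae_{m_{a,\rho_a}}$ for $a=1,\ldots,D$. These monomials are distinct. Hence $\nabla_{g_1}\cdots\nabla_{g_D}w_i(0)$ is the sum of those terms of \eqref{eq:expansion}, evaluated at $f=\sum g_a$, for which the support of $\mu$ is exactly $\{m_{1,\rho_1},\ldots,m_{D,\rho_D}\}$. By Lemma \ref{lem:design}, there is no such term unless $\rho_1=\cdots=\rho_D$. In that case the only one is $\mu=\kappa$, because $|\mu|=p^i-1=|\kappa|$.

It remains to compute $c_{i,\kappa}$. In a decomposition \eqref{eq:decomposition} of $\kappa$, the vector $\mu^{(1)}$ is a non-zero relation supported on the same monomials. It is a rational multiple of $\kappa$ by Lemma \ref{lem:design}, and an integer multiple since $\kappa$ has an entry $1$. This forces $r=1$. Therefore $c_{i,\kappa}=p^{1-i}\binom{p^i-1}{\kappa}$, and \eqref{eq:legendre} gives
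\[
\ord(c_{i,\kappa})=1-i+\frac{D-(p-1)i}{p-1}=0.
\]
We take $\theta$ to be the reduction of $c_{i,\kappa}$.
\end{proof}

\subsection{Character sums}

\begin{thm}\label{thm:character}
Let $h\geq1$, and let $\chi$ be a non-trivial character of the additive group $k^h$. If $p=2$, assume that $\chi$ does not factor through the first coordinate. Then there exists $c>0$ such that
\[
\bigl|\E_f\,\chi(v_1(f),\ldots,v_h(f))\,\lambda(f)\bigr|\leq e^{-cN^2}
\]
for all large $N$ and all characters $\lambda$ of the additive group $S_N$.
\end{thm}

\begin{proof}
Write $\chi(v)=\prod_j\chi_j(v_j)$, and let $i$ be the largest index with $\chi_i\neq1$. Then $(p,i)\neq(2,1)$, so Convention \ref{conv:kappa} applies with $D=D_i$. By Lemma \ref{lem:normal}, we have
\[
\chi(v_1(f),\ldots,v_h(f))=\chi_i(\bar w_i(f))\,\Theta(y_i(f))
\]
for a function $\Theta$ of absolute value one on the finite group $A_i$, which does not depend on $N$. Expanding $\Theta$ in characters, we are reduced to bounding the average of
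\[
\chi_i(\bar w_i(f))\,\eta(y_i(f))\,\lambda(f)
\]
for each character $\eta$ of $A_i$.

For $j<i$, Proposition \ref{prop:degree} shows that the $D$-fold differences of $w_j$ have valuation at least
\[
\frac{D_i-D_j}{p-1}=2(i-j)\geq i-j+1.
\]
So the $D$-fold differences of $y_i\colon S_N\to A_i$ vanish. Those of the phase of $\lambda$ vanish because $D\geq2$. We may therefore apply Lemma \ref{lem:weyl}, with $e^{2\pi\sqrt{-1}\,\tau}=\chi_i\circ T_i$ and with $V_a$ the span of the $e_{m_{a,\rho}}$ for $\rho\in R$. By Proposition \ref{prop:diagonal}, the $2^D$-th power of the absolute value of the average is at most
\[
\Bigl(\E_{z\in k^D}\,\chi_i\bigl(\theta z_1^{\kappa_1}\cdots z_D^{\kappa_D}\bigr)\Bigr)^{\#R}
=\bigl(1-(1-q^{-1})^{D-1}\bigr)^{\#R}.
\]
For the equality, note that $z\mapsto z^{\kappa_1}$ permutes $k$, so the average over $z_1$ is the indicator function of $z_2\cdots z_D=0$. Since $\#R$ grows like $N^2$, the assertion follows.
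\end{proof}

\section{Equidistribution for smooth hypersurfaces}\label{sec:smooth}

\begin{conv}
In this section, we put $\delta:=\lfloor(N-1)/p\rfloor$, so that $2\delta+1\leq p\delta+1\leq N$. For a reduced closed subscheme $Z\subseteq\PP^{N-1}_k$, let $H_Z(j)$ be the dimension of the degree $j$ part of its homogeneous coordinate ring. A finite set $\Sigma$ of closed points is \emph{separated} if $H_\Sigma(\delta)=\deg\Sigma$. This holds whenever $\deg\Sigma\leq\delta+1$. We write $V_\Sigma\subseteq S_N$ for the subspace of forms that are singular at every point of $\Sigma$.
\end{conv}

\subsection{Singular points of small degree}

\begin{lem}\label{lem:jets}
If $\Sigma$ is separated, then $\Prob(f\in V_\Sigma)=q^{-N\deg\Sigma}$.
\end{lem}

\begin{proof}
The space of $1$-jets at a geometric point of $\PP^{N-1}$ has dimension $N$. We must show that $S_N$ surjects onto the $1$-jets along $\Sigma$, and we may check this over $\bar k$. For each geometric point $x$ of $\Sigma$, there is a form $g$ of degree $\delta$ that vanishes at all the other points but not at $x$. Since $N-2\delta\geq1$, the multiples of $g^2$ of degree $N$ realize every $1$-jet at $x$, and they have zero $1$-jet at the other points.
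\end{proof}

\begin{prop}\label{prop:independence}
Fix $h\geq0$. There exists $c>0$ such that, for all large $N$, all $\xi\in k^h$, and all $\Sigma$ with $\deg\Sigma\leq\delta$, we have
\[
\bigl|\Prob\bigl(f\in V_\Sigma,\ (v_1(f),\ldots,v_h(f))=\xi\bigr)-q^{-h}q^{-N\deg\Sigma}\bigr|\leq e^{-cN^2}.
\]
\end{prop}

\begin{proof}
The probability equals
\[
q^{-h}\sum_\chi\overline{\chi(\xi)}\;\E_f\,\chi(v_1(f),\ldots,v_h(f))\,\mathbf 1_{V_\Sigma}(f),
\]
where $\chi$ runs over the characters of $k^h$. The trivial character gives the main term by Lemma \ref{lem:jets}. The function $\mathbf 1_{V_\Sigma}$ is an average of characters of $S_N$, so Theorem \ref{thm:character} bounds the other terms, except when $p=2$ and $\chi$ factors through the first coordinate.

In that case $v_1(f)$ is the coefficient of $x_1\cdots x_N$ in $f$. We show that this linear form is non-zero on $V_\Sigma$, so that the term vanishes. As $\deg\Sigma\leq N-2$, there is a basis $l_1,\ldots,l_N$ of the linear forms over $k$ such that $l_1$ and $l_2$ vanish on $\Sigma$. Then $l_1\cdots l_N\in V_\Sigma$. The coefficient of $x_1\cdots x_N$ in this product is the permanent of the matrix of the $l_j$. In characteristic two it equals the determinant, which is non-zero.
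\end{proof}

\subsection{Singular points of large degree}

\begin{lem}\label{lem:growth}
If a closed point $x$ is not separated, then $H_x(\delta)\geq\delta H_x(1)/2\geq\delta$.
\end{lem}

\begin{proof}
Let $L$ be the residue field of $x$. We may assume that $x_N$ does not vanish at $x$. Let $A\subseteq L$ be the span of the values of the $x_j/x_N$. Then $1\in A$, the space $A$ generates $L$ over $k$, and $H_x(j)=\dim A^j$. By assumption, $A^j\neq L$ for $j\leq\delta$. In particular $L\neq k$, so $\dim A\geq2$.

Let $0\leq j<\delta$, and let $H$ be the stabilizer of $A^{j+1}$ in $L$. Then $H\neq L$, so $A\not\subseteq H$ and $\dim HA\geq2\dim H$. Applying Theorem \ref{thm:kneser} to $A^j$ and $HA$, whose product is $A^{j+1}$, we obtain
\[
\dim A^{j+1}\geq\dim A^j+\dim HA-\dim H\geq\dim A^j+\tfrac12\dim A.
\]
Summing over $j$ gives the assertion.
\end{proof}

\begin{lem}\label{lem:exposure}
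Let $\Lambda\subseteq\PP^{N-1}_k$ be a linear subspace of dimension $r-1$, and let $U\subseteq\Lambda$ be open. Let $G_1,\ldots,G_n$ be random forms of degree at most $N$, where $n\geq r$. Suppose that
\[
\Prob\bigl(G_j|_Z=0\bigm|G_1,\ldots,G_{j-1}\bigr)\leq q^{-H_Z(\delta)}
\]
for every $j$ and every integral closed subscheme $Z\subseteq\Lambda$ meeting $U$. Then, for $Q>0$, the probability that the $G_j$ have a common zero at a closed point $x\in U$ with $H_x(\delta)\geq Q$ is at most
\[
2^n\bigl(N^rq^{-Q}\bigr)^{n-r+1}.
\]
\end{lem}

\begin{proof}
Let $Y_j\subseteq\Lambda$ be the common zero set of $G_1,\ldots,G_j$, with $Y_0=\Lambda$. By B\'ezout's theorem, the sum of $\deg(Z)N^{\dim Z}$ over the irreducible components $Z$ of $Y_j$ does not increase with $j$. Hence $Y_j$ has at most $N^r$ components.

Call $j$ \emph{bad} if $G_j$ vanishes on a component $Z$ of $Y_{j-1}$ that meets $U$ and has $H_Z(\delta)\geq Q$. Given $G_1,\ldots,G_{j-1}$, this has probability at most $N^rq^{-Q}$. Let $x$ be a common zero as in the statement. Every $Z$ containing $x$ satisfies $H_Z(\delta)\geq H_x(\delta)\geq Q$. So $\dim_xY_j<\dim_xY_{j-1}$ whenever $j$ is not bad, and this can happen at most $r-1$ times. Thus at least $n-r+1$ indices are bad. We conclude by summing over all sets of $n-r+1$ indices.
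\end{proof}

\begin{prop}\label{prop:tail}
For every integer $d\geq1$, we have
\[
\limsup_{N\to\infty}\Prob(f\text{ is singular at a closed point of degree}>d)\leq\sum_{j>d}\frac1{j(q^j-1)}.
\]
\end{prop}

\begin{proof}
There are at most $q^{jN}/(j(q^j-1))$ closed points of degree $j$. By Lemma \ref{lem:jets}, the separated ones contribute at most the right-hand side. We put $r:=\lceil\sqrt N\rceil$ and show that the non-separated points $x$ contribute $o(1)$.

First, we treat those with $H_x(1)>r$. They satisfy $H_x(\delta)\geq\delta r/2$ by Lemma \ref{lem:growth}. Consider the chart $U=\{x_N\neq0\}$, with affine coordinates $z_1,\ldots,z_{N-1}$. Following \cite{Poo}, we generate the dehomogenization of $f$ as
\[
f=f_0+z_1g_1^p+\cdots+z_{N-1}g_{N-1}^p+g_N^p,
\]
where $f_0,g_1,\ldots,g_N$ are independent and uniformly distributed polynomials, with $\deg f_0\leq N$ and $\deg g_j\leq\delta$. Then $f$ is uniformly distributed. Let $G_j$ be the homogenization of $\partial f/\partial z_j=\partial f_0/\partial z_j+g_j^p$ for $j<N$, and let $G_N$ be that of $f$. The data $f_0,g_1,\ldots,g_{j-1}$ determine $G_1,\ldots,G_{j-1}$. Given these data, the condition $G_j|_Z=0$ prescribes the restriction of $g_j^p$ to $Z\cap U$, and hence that of $g_j$, because $Z$ is reduced. So it has probability at most $q^{-H_Z(\delta)}$. By Lemma \ref{lem:exposure} with $\Lambda=\PP^{N-1}$, applied in each of the $N$ charts, these points contribute at most
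\[
N\cdot2^NN^Nq^{-\delta r/2}.
\]
This tends to zero since $\delta r\sim N^{3/2}/p$.

Next, we treat those with $H_x(1)\leq r$. Each lies in a $k$-rational linear subspace $\Lambda$ of dimension $r-1$, and there are at most $q^{rN}$ such subspaces. Fix one. After a linear change of coordinates, we may assume that $\Lambda=\{x_{r+1}=\cdots=x_N=0\}$. The restrictions to $\Lambda$ of $\partial f/\partial x_j$ for $j>r$ are $N-r$ independent and uniformly distributed forms of degree $N-1$. Each vanishes on an integral $Z\subseteq\Lambda$ with probability $q^{-H_Z(N-1)}\leq q^{-H_Z(\delta)}$. By Lemmas \ref{lem:growth} and \ref{lem:exposure}, these points contribute at most
\[
q^{rN}\,2^N\bigl(N^rq^{-\delta}\bigr)^{N-2r+1}=q^{-(1+o(1))N^2/p},
\]
which also tends to zero.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $\mathcal E$ be the event $(v_1(f),\ldots,v_h(f))=\xi$. Fix $d\geq1$. Let $\mathcal P$ be the set of closed points of $\PP^{N-1}_k$ of degree at most $d$, and let $n(f)$ be the number of points of $\mathcal P$ at which $f$ is singular. Counting closed points of each degree gives
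\[
\lim_{N\to\infty}\sum_{x\in\mathcal P}q^{-N\deg x}=\alpha_d:=\sum_{j=1}^d\frac1{j(q^j-1)},
\]
and each summand on the left is at most $q^{-N}$.

Fix $l\geq0$. There are $q^{O(N)}$ subsets $\Sigma\subseteq\mathcal P$ with $l$ elements, and all have $\deg\Sigma\leq ld\leq\delta$ for large $N$. Hence Proposition \ref{prop:independence} gives
\[
\E_f\,\mathbf 1_{\mathcal E}(f)\binom{n(f)}{l}
=q^{-h}\sum_{\#\Sigma=l}\ \prod_{x\in\Sigma}q^{-N\deg x}+o(1)\longrightarrow q^{-h}\frac{\alpha_d^{\,l}}{l!}.
\]
The partial sums of $\sum_l(-1)^l\binom{n(f)}{l}$ are alternately upper and lower bounds for the indicator function of $n(f)=0$. It follows that
\[
\lim_{N\to\infty}\Prob(\mathcal E\text{ and }n(f)=0)=q^{-h}e^{-\alpha_d}.
\]
By Proposition \ref{prop:tail}, we may let $d\to\infty$ and obtain
\[
\lim_{N\to\infty}\Prob(\mathcal E\text{ and }f\in S_N^{\mathrm{sm}})=q^{-h}e^{-\alpha_\infty}.
\]
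Finally, $\alpha_\infty=\sum_{j,m\geq1}q^{-jm}/j=-\sum_{m\geq1}\log(1-q^{-m})$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thmA} and Corollary \ref{corB}]
Dividing Theorem \ref{thmD} by its case $h=0$, we see that $(v_1(f),\ldots,v_h(f))$ becomes uniformly distributed in $k^h$ as $f$ runs over $S_N^{\mathrm{sm}}$. By Proposition \ref{prop:parameters}, Theorem \ref{thmA} follows from Lemma \ref{lem:buds} (2), and the limit in Corollary \ref{corB} from Lemma \ref{lem:buds} (1). The last assertion of Corollary \ref{corB} holds because $\sum_{h\geq1}(q-1)q^{-h}=1$ and the Artin--Mazur height equals the quasi-$F$-split height \cite[Theorem 4.5]{Yob}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Let $h:=[L:\Q_p]$. Let $\mathcal V_h$ be the set of sequences $v$ with $v_1=\cdots=v_{h-1}=0$ and $v_h\neq0$. It is a compact open subset of $\F_p^{\Z_{>0}}$ of Haar measure $(p-1)p^{-h}$. Here $\cD=\Z_p[[F]]$ is commutative. By Weierstrass preparation, for $v\in\mathcal V_h$ the series $u_v$ is a unit times a monic Eisenstein polynomial $P_v$ of degree $h$.

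First, we show that the Frobenius endomorphism $\pi$ of $\Gamma_v$ is a root of $P_v$. The coefficient of $t^n$ in $\ell_v^{-1}$ lies in $\frac1{n!}\Z_p$, so $\ell_v^{-1}(pt)\in p\Z_p[[t]]$. Applying $\ell_v^{-1}$ to \eqref{eq:functional} and reducing modulo $p$ gives $u_v(\pi)=0$ in $\operatorname{End}(\Gamma_v)$. Thus $P_v(\pi)=0$.

Next, we show that $v\mapsto P_v$ is a homeomorphism onto the set of monic Eisenstein polynomials of degree $h$, preserving the normalized Haar measures. It is bijective, since the inverse sends $P$ to the Teichm\"uller digits of $p$ in the discrete valuation ring $\cD/(P)$ with respect to the uniformizer $F$. Let $m>h$. Then $v$ and $v'$ agree in all indices less than $m$ if and only if $u_{v'}\in(P_v,F^m)$, that is, $P_{v'}-P_v\in(P_v,F^m)$. This says that $P_{v'}-P_v$ lies in the lattice
\[
\Bigl\{\sum_{j=0}^{h-1}z_jF^j\Bigm|z_j\in\Z_p,\ h\ord(z_j)+j\geq m\text{ for all }j\Bigr\},
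\]
which does not depend on $v$. So the cylinder sets of a given level correspond to cosets of one lattice, and the claim follows.

By Krasner's lemma, the polynomials that generate a field isomorphic to $L$ form an open and closed subset. Serre \cite{Ser} shows, in proving his mass formula, that its normalized measure is $p^{-(d(L)-h+1)}/\#\Aut(L/\Q_p)$. The corresponding subset of $\mathcal V_h$ is defined by a condition on finitely many $v_i$, so Theorem \ref{thmD} applies to it. Multiplying by $(p-1)p^{-h}$ gives the stated limit.
\end{proof}

\section{Examples}

\begin{eg}[The first two invariants in characteristic two]
Let $p=2$. Then $w_1=[a_0]$ and $w_2=(b_2-[a_0]^3)/2$. If $m$ and $-2m$ both lie in $M$, then $m=0$. Hence
\[
\bar w_2=\sum_{\{m,m',m''\}}a_ma_{m'}a_{m''},
\]
where the sum runs over the three-element subsets of $M$ with $m+m'+m''=0$. This is the case $D_2=3$ and $\kappa=(1,1,1)$ of Convention \ref{conv:kappa}. The next function $w_3$ has degree $7$ in the coefficients, while its reduction is killed by any $D_3+1=6$ differences.
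\end{eg}

\begin{eg}[Height two over $\F_2$]
By Corollary \ref{corB}, a quarter of the smooth Calabi--Yau hypersurfaces over $\F_2$ have height two in the limit. Corollary \ref{corC} divides them among the six ramified quadratic extensions of $\Q_2$. Each of $\Q_2(\sqrt{-1})$ and $\Q_2(\sqrt3)$ has density $1/16$, and each of $\Q_2(\sqrt{\pm2})$ and $\Q_2(\sqrt{\pm6})$ has density $1/32$. In contrast, a supersingular elliptic curve over $\F_2$ has Frobenius trace $0$ or $\pm2$, so it gives only $\Q_2(\sqrt{-2})$ or $\Q_2(\sqrt{-1})$.
\end{eg}

\end{document}
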